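\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks[4]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\mf}{\mathfrak}
\newcommand{\g}{\mf{g}}
\newcommand{\h}{\mf{h}}
\newcommand{\n}{\mf{n}}
\newcommand{\m}{\mf{m}}
\newcommand{\lv}{\mf{l}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bK}{\overline{K}}
\newcommand{\bd}{\mathbf{d}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
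\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}

\title[Reeder's Conjecture and the strong Macdonald theorem]{On Reeder's Conjecture and the strong Macdonald theorem for small representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every simple Lie algebra $\g$ and every $k\geq 2$ we compute the cohomology of $\g[z]/z^k$, relative to $\g$, with coefficients in a small representation. The case $k=2$ gives a uniform proof of Reeder's Conjecture. We also settle the stronger conjecture of De Concini and Papi: their map is an isomorphism for all small representations, and it is injective for all representations only in types $A_1$ and $A_2$.
\end{abstract}

\maketitle

\section{Introduction}
Throughout, $\g$ is a complex simple Lie algebra of rank $r$, with adjoint group $G$, Cartan subalgebra $\h$, root system $\Phi$, root lattice $Q$, Weyl group $W$ and exponents $m_1,\dots,m_r$. We fix positive roots $\Phi^+$ and write $\theta$ for the highest root and $\theta_s$ for the highest short root. The Killing form $(\,,)$ identifies $\g$ and $\h$ with their duals. An irreducible representation $V=V_\lambda$ is \emph{small} if $\lambda\in Q$ and no weight of $V$ is twice a root. Its zero weight space $V^0$ is a $W$-module.

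For $\lambda\in Q$, Reeder \cite{Reeder} showed that the multiplicity of $V_\lambda$ in the exterior algebra $\Lambda\g$ equals $2^r\dim V_\lambda^0$ exactly when $V_\lambda$ is small. He also predicted the degrees in which these copies occur. Let $\cH=\bigoplus_j\cH^j$ be the graded space of $W$-harmonic polynomials on $\h$.

\begin{conj}[Reeder]\label{RC}
If $V$ is small, then for every $n$
\[
\dim\Hom_\g(V,\Lambda^n\g)=\sum_{l+2j=n}\dim\Hom_W(V^0,\Lambda^l\h\otimes\cH^j).
\]
\end{conj}

The conjecture has been established one type at a time, by computing both sides. Type $A$ follows from formulae of Stembridge \cite{St1} and of Kirillov, Pak \cite{KP} and Molchanov. Di Trani proved it in types $B$ and $C$ in \cite{DT1}; in \cite{DT2} he proved it in type $D$ and checked the exceptional types by computer. A case by case verification by Stembridge is also reported in \cite[Section 3]{RS}.

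We prove a more general statement, by an argument that uses neither the classification nor a computer. Let $\g[z]/z^k$ act on $V$ through evaluation at $z=0$.

\begin{theorem}\label{A}
Let $V$ be small and $k\geq2$. There is an isomorphism of bigraded spaces
\[
H^\bullet(\g[z]/z^k,\g;V)\;\cong\;(\Lambda\h\otimes\cH\otimes V^0)^W\otimes\Lambda[\,\eta_{i,n}\mid 1\leq i\leq r,\ 2\leq n<k\,].
\]
Here $\Lambda^l\h\otimes\cH^j$ has degree $l+2j$ and $z$-weight $l+kj$, while $\eta_{i,n}$ has degree $2m_i+1$ and $z$-weight $km_i+n$.
\end{theorem}

For $k=2$ the left hand side is $(\Lambda\g\otimes V)^G$, and we obtain Conjecture \ref{RC}. For trivial $V$ the statement is the strong Macdonald theorem of Fishel, Grojnowski and Teleman \cite{FGT}, whose work is the base of our induction. We also extend their computation for the current superalgebra to small coefficients. This expresses the coefficient $C_\lambda(q,t)$ of every small character in the Macdonald kernel in terms of $V_\lambda^0$ (Theorem \ref{super}).

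Two stronger forms of Conjecture \ref{RC} have been proposed. Reiner and Shepler \cite[Conjecture 3.2]{RS} asked for an isomorphism of modules over the invariants. De Concini and Papi \cite{DP} proved this for the adjoint and little adjoint representations and observed that it fails in general. We show that it holds for all small $V$ after passing to an associated graded module (Corollary \ref{bigraded}).

The second form concerns an explicit map. Let $\bd:\g\to\Lambda^2\g$ be the transpose of the bracket, and let $\tau:S(\h)\to\Lambda\g$ be the algebra homomorphism extending $\bd|_\h$. The transpose of
\[
\Lambda\h\otimes\cH\longrightarrow\Lambda\g,\qquad a\otimes p\longmapsto a\wedge\tau(p),
\]
is a graded map $\Psi:\Lambda\g\to\Lambda\h\otimes\cH$. For each finite dimensional irreducible $V$ it induces
\[
\Psi^V:\Hom_\g(V,\Lambda\g)\longrightarrow\Hom_W(V^0,\Lambda\h\otimes\cH),\qquad f\longmapsto\Psi\circ f|_{V^0}.
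\]
De Concini and Papi \cite[Section 7]{DP}, who call this map $\Phi^V$, conjectured that it is always injective.

\begin{theorem}\label{B}\
\begin{enumerate}
\item If $V$ is small, then $\Psi^V$ is an isomorphism.
\item $\Psi^V$ is injective for every $V$ if and only if $\g$ is of type $A_1$ or $A_2$.
\end{enumerate}
\end{theorem}

By Reeder's multiplicity count, neither Theorem \ref{A} for $k=2$ nor Theorem \ref{B}(1) holds for any other $V_\lambda$ with $\lambda\in Q$.

Sections 2 and 3 introduce our tools and state the result behind both theorems. It is an extension of Broer's restriction theorem \cite{Broer} to a family of complexes indexed by a level $l\geq 0$ (Theorem \ref{main}). Section 4 contains its proof. Induction on the rank and a depth argument dispose of the low levels. A cohomological version of the minuscule and quasi minuscule recurrences of Stembridge \cite{St2}, which are the main tool of \cite{DT1,DT2}, relates all the levels $l>r$ to each other. A symmetry of the Euler characteristic then settles the levels in between. In Section 5 we deduce Theorems \ref{A} and \ref{B}. Two propositions used in Section 4 are proved in Sections 6 and 7.

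\section{The Macdonald Complex}
The Macdonald kernel is the series of virtual characters of $G$
\[
\Delta(q,t)=\prod_{n\geq0}\frac{\det(1-q^{n+1}\Ad)}{\det(1-q^nt\Ad)}=\sum_\lambda C_\lambda(q,t)\,\mathrm{ch}\,V_\lambda .
\]
It is the Euler characteristic of a complex that we now describe.

Let $A=\C[\g]^G=\C[\h]^W=\C[p_1,\dots,p_r]$, with $p_i$ homogeneous of degree $m_i+1$, and let $\m=(p_1,\dots,p_r)\subset A$. Let $T$ be the maximal torus with Lie algebra $\h$, let $\n$ be the sum of the positive root spaces, and let $\cN$ be the nilpotent cone. We use the following results of Kostant \cite{Ko1}. For every finite dimensional $G$-module $Y$, the $A$-module $(\C[\g]\otimes Y)^G$ is free of finite rank. The variety $\cN$ is normal with coordinate ring $\C[\g]/\m\C[\g]$, and its non regular elements have codimension two. At a regular $x$, the gradients $\nabla p_i(x)$ form a basis of the centralizer of $x$.

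Consider the series
\[
x(z)=\sum_{n\geq0}x_nz^n,\qquad\psi(z)=\sum_{n\geq1}\psi_nz^n,
\]
where each $x_n$ is an element of $\g$ whose coordinates are independent even variables, and each $\psi_n$ is one whose coordinates are independent odd variables. Let $K$ be the free graded commutative algebra on all these coordinates, with differential
\begin{equation}\label{d}
d\psi=-\tfrac12[\psi,\psi],\qquad dx=-[\psi,x].
\end{equation}
This is the Chevalley--Eilenberg complex of $z\g[[z]]$ with coefficients in the polynomial functions on $\g[[z]]$. The group $G$ acts on $K$, and $d$ is linear over $\C[x_0]=\C[\g]$. Define $G$-invariant cocycles by
\begin{equation}\label{peta}
p_i(x(z))=\sum_{n\geq0}p_{i,n}z^n,\qquad\bigl(\nabla p_i(x(z)),z\partial_z\psi(z)\bigr)=\sum_{n\geq1}\eta_{i,n}z^n .
\end{equation}
Thus $p_{i,0}=p_i$. We rely on three further known results.

\begin{theorem}[{\cite[Theorem B]{FGT}}]\label{FGT}
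$H^\bullet(K^G)$ is the free graded commutative algebra on the classes of $p_{i,n}$ $(n\geq0)$ and $\eta_{i,n}$ $(n\geq1)$.
\end{theorem}

\begin{theorem}[{Musta\c t\u a, Eisenbud, Frenkel \cite[Theorem A.4]{Mu}}]\label{jets}
The ring $\C[x_0,x_1,\dots]$ is a free module over the polynomial ring $\C[p_{i,n}\mid 1\leq i\leq r,\ n\geq0]$.
\end{theorem}

\begin{theorem}[Hesselink \cite{He}]\label{Hes}
The structure sheaf of the Springer resolution of $\cN$ has global sections $\C[\cN]$ and no higher cohomology. Equivalently, for every finite dimensional $G$-module $Y$, restriction is a quasi-isomorphism
\[
(\C[\cN]\otimes Y)^G\longrightarrow C^\bullet(\n;\C[\n]\otimes Y)^T,
\]
where $C^\bullet$ denotes the Chevalley--Eilenberg complex.
\end{theorem}

It is convenient to remove all the generators in Theorem \ref{FGT} except $p_{i,0}$ and $\eta_{i,1}$. Let $\cB\subset K^G$ be the free subalgebra generated by $p_{i,n}$ $(n\geq1)$ and $\eta_{i,n}$ $(n\geq2)$. Let $\overline{\cB}$ be obtained from $\cB$ by adjoining $G$-invariant odd variables $\zeta_{i,n}$ and even variables $u_{i,n}$ with
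\begin{equation}\label{zu}
d\zeta_{i,n}=p_{i,n}\quad(n\geq1),\qquad du_{i,n}=\eta_{i,n}\quad(n\geq2).
\end{equation}
Then $H^\bullet(\overline{\cB})=\C$. For a differential graded $\cB$-module $Y$ we put $\overline Y=\overline{\cB}\otimes_{\cB}Y$. In particular $\bK=K[\zeta,u]$. We use the three gradings of Table \ref{gradings}. The differential raises the degree by one and preserves the other two gradings.

\begin{table}[ht]
\centering
\caption{Gradings of the generators of $\bK$}\label{gradings}
\begin{tabular}{c|c|c|c}
\textbf{Generator}&\textbf{Degree}&\textbf{Level}&\textbf{$x$-degree}\\\hline
$x_n$, $n\geq0$&$0$&$n$&$1$\\
$\psi_n$, $n\geq1$&$1$&$n$&$0$\\
$\zeta_{i,n}$, $n\geq1$&$-1$&$n$&$m_i+1$\\
$u_{i,n}$, $n\geq2$&$0$&$n$&$m_i$
\end{tabular}
\end{table}

A subscript $l$ denotes the part of level $l$. The complex $\bK_l$ is bounded, and its terms have the form $\C[\g]\otimes Y$ with $Y$ finite dimensional. For a finite dimensional $G$-module $V$ set
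\[
K(V)=(K\otimes V)^G,\qquad\bK(V)=(\bK\otimes V)^G .
\]
Each $\bK_l(V)$ is a bounded complex of graded free $A$-modules of finite rank. We write $\chi$ for the Euler characteristic, a series in $t$ that records the $x$-degree. Since $\Delta(q,t)$ is self dual, Table \ref{gradings} gives
\begin{equation}\label{euler}
\sum_{l\geq0}q^l\chi(\bK_l(V_\lambda))=C_\lambda(q,t)\prod_{i=1}^r\prod_{n\geq1}\frac{1-q^nt^{m_i+1}}{1-q^{n+1}t^{m_i}} .
\end{equation}

\begin{lemma}\label{bar}
A morphism $Y\to Y'$ of differential graded $\cB$-modules with non negative levels is a quasi-isomorphism if and only if $\overline Y\to\overline{Y'}$ is one.
\end{lemma}
\begin{proof}
Passing to the cone, we have to show that a module $Y$ is acyclic if and only if $\overline Y$ is. Filter $\overline Y_l$ by the level carried by the variables $\zeta,u$. The first step is $Y_l$, and the other quotients are sums of shifts of the $Y_{l'}$ with $l'<l$. Both implications follow by induction on $l$.
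\end{proof}

\begin{lemma}\label{lower}
The complex $\bK_l(V)/\m\bK_l(V)$ has no cohomology in negative degrees. If $l=1$, it has none in degree $0$ either.
\end{lemma}
\begin{proof}
It is enough to prove the same for $\bK_l/\m\bK_l$. Filter it by the number of factors $\psi$. The associated graded differential is the Koszul differential $\zeta_{i,n}\mapsto p_{i,n}$. By Theorem \ref{jets} its cohomology is concentrated in the part that involves no $\zeta$, and this part lies in non negative degrees.

For $l=1$ the complex is $\C[\cN]^r\to\C[\cN]\otimes\g\to\C[\cN]\otimes\g$, in degrees $-1,0,1$. A cocycle of degree $0$ is a morphism $\varphi:\cN\to\g$ with $[x,\varphi(x)]=0$. On the regular orbit we have $\varphi=\sum\varphi_i\nabla p_i$ with regular functions $\varphi_i$. These extend to $\cN$ by normality, so $\varphi$ is a coboundary.
\end{proof}

\section{Small Representations and Restriction to the Cartan Subalgebra}
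We now describe the Weyl group side. Let $\Omega(\h)=\C[\h]\otimes\Lambda\h$ be the algebra of polynomial differential forms on $\h$, and put
\[
\Omega_V=\bigoplus_{l=0}^r\Omega_V^l,\qquad\Omega^l_V=(\Omega^l(\h)\otimes V^0)^W .
\]
We give $\Omega_V^l$ degree and level $l$, and its $x$-degree is the degree in $\C[\h]$. Since $\C[\h]=A\otimes\cH$, the $A$-module $\Omega_V$ is free, and
\begin{equation}\label{modm}
\Omega_V/\m\Omega_V=(\Lambda\h\otimes\cH\otimes V^0)^W .
\end{equation}
By Molien's formula, the analogue of the series \eqref{euler} for $\Omega_V$ is
\[
M_V(q,t)=\frac1{|W|}\sum_{w\in W}\mathrm{tr}(w,V^0)\,\frac{\det_\h(1-qw)}{\det_\h(1-tw)} .
\]
As $w$ and $w^{-1}$ have the same eigenvalues on $\h$, we have
\begin{equation}\label{Msym}
M_V(q^{-1},t^{-1})=(t/q)^rM_V(q,t).
\end{equation}

\begin{theorem}[Broer \cite{Broer}]\label{Broer}
If $V$ is small, restriction is an isomorphism $(\C[\g]\otimes V)^G\to(\C[\h]\otimes V^0)^W$. In particular $V^G=(V^0)^W$.
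\end{theorem}

The coordinates of $x_0$ and $\psi_1$ generate a copy of $\Omega(\g)=\C[\g]\otimes\Lambda\g$ inside $K$. By Table \ref{gradings}, the degree of a monomial in $\bK$ is at most its level, with equality exactly on $\Omega(\g)$. The only generators for which the difference is one are $x_1$ and $\psi_2$, and $dx_1=-[\psi_1,x_0]$, $d\psi_2=-\frac12[\psi_1,\psi_1]$. Let $J\subset\Omega(\g)$ be the ideal generated by the coordinates of $[\psi_1,x_0]$ and $[\psi_1,\psi_1]$, and put
\[
R=\Omega(\g)/J=\bigoplus_lR^l,\qquad R^l_V=(R^l\otimes V)^G,
\]
where $l$ is the degree in $\psi_1$. Then $H^l(\bK_l(V))=R_V^l$.

Restricting $x_0$ and $\psi_1$ to $\h$, and sending all other generators to zero, kills $J$. It therefore defines a morphism of complexes $\res:\bK(V)\to\Omega_V$, where $\Omega_V$ has zero differential.

\begin{theorem}\label{main}
If $V$ is small, then $\res:\bK(V)\to\Omega_V$ is a quasi-isomorphism. That is, $H^i(\bK_l(V))=0$ for $i\neq l$, and $\res:R_V^l\to\Omega_V^l$ is bijective for all $l$.
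\end{theorem}

\begin{rmk}
The ring $R$ describes an even and an odd element of $\g$ all of whose brackets vanish. For two even elements, Ginzburg \cite{Gi} proved a restriction theorem for small representations on the normalization of the commuting variety.
\end{rmk}

Let $\partial$ be the de Rham differential of $\Omega(\g)$, given by $x_0\mapsto\psi_1\mapsto0$, and let $\iota$ be the odd derivation $\psi_1\mapsto x_0\mapsto0$. Both preserve $J$ and commute with $G$ and with restriction to $\h$. The operator $\partial\iota+\iota\partial$ multiplies a monomial by its number of factors. This gives the following lemma.

\begin{lemma}\label{deRham}
The complexes $(R_V,\partial)$ and $(\Omega_V,\partial)$ are exact in positive degrees. In particular $\Omega^r_V=\partial\Omega_V^{r-1}$, and if $R_V^{r-1}\to\Omega_V^{r-1}$ is onto, then so is $R_V^r\to\Omega_V^r$.
\end{lemma}

\section{The Restriction Theorem}
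In this section we prove Theorem \ref{main}. Let $Z_l(V)$ be the augmented complex
\[
\cdots\longrightarrow\bK^{\,l-1}_l(V)\longrightarrow\bK^{\,l}_l(V)\xrightarrow{\ \res\ }\Omega^l_V\longrightarrow0,
\]
with $\Omega^l_V$ placed in degree $l+1$. We have to show that it is acyclic. For $l>r$ it coincides with $\bK_l(V)$. For a bounded complex $X$, let $\tp X$ be the largest $i$ with $H^i(X)\neq0$, or $-\infty$ if $X$ is acyclic. The next two propositions are proved in Sections 6 and 7.

\begin{proposition}\label{local}
Assume that Theorem \ref{main} holds for simple Lie algebras of rank less than $r$. If $V$ is small, then $H^\bullet(Z_l(V))$ is finite dimensional for every $l$.
\end{proposition}

\begin{proposition}\label{period}
Let $V_\lambda$ be small, with $\lambda\neq0$. Assume that $\bK_l(V_\nu)$ is acyclic for all $l>r$ and all dominant $\nu<\lambda$. Then there is an integer $b$ such that, for all $l>r$,
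\[
\tp\bK_{l+1}(V_\lambda)=\tp\bK_l(V_\lambda),\qquad\chi(\bK_{l+1}(V_\lambda))=t^b\chi(\bK_l(V_\lambda)).
\]
\end{proposition}

We also need a form of the acyclicity lemma of Peskine and Szpiro \cite{PS}.

\begin{lemma}\label{depth}
Let $Z$ be a bounded complex of graded free $A$-modules of finite rank, with finite dimensional cohomology. If $H^i(Z/\m Z)=0$ for $i<a$, then $H^i(Z)=0$ for $i<a+r$.
\end{lemma}
\begin{proof}
Let $i$ be minimal with $H^i(Z)\neq0$. The group $\Tor_r^A(H^i(Z),\C)$ is the socle of $H^i(Z)$, so it is not zero. It is a corner term of the spectral sequence $\Tor^A_p(H^j(Z),\C)\Rightarrow H^{j-p}(Z/\m Z)$, so it survives. Hence $i-r\geq a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We use induction on $r$ and, for fixed $\g$, on $\lambda$ in the dominance order. If $V_\lambda$ is small, so is every $V_\nu$ with $\nu<\lambda$.

Let $\lambda=0$. By Theorem \ref{FGT} and Lemma \ref{bar}, $H^\bullet(\bK^G)=A\otimes\Lambda[\eta_{1,1},\dots,\eta_{r,1}]$. Since $\eta_{i,1}=\partial p_i$, the claim is Solomon's theorem \cite{So} that $\Omega(\h)^W=A\otimes\Lambda[\partial p_1,\dots,\partial p_r]$.

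Now let $V=V_\lambda$ with $\lambda\neq0$, and write $Z_l=Z_l(V)$. By induction, Propositions \ref{local} and \ref{period} apply.

\smallskip
\emph{Step 1: $Z_l$ is acyclic for $l\leq\max(1,r-2)$.} For $i\leq l$, the group $H^i(Z_l/\m Z_l)$ is contained in $H^i(\bK_l(V)/\m\bK_l(V))$. So Lemmas \ref{lower} and \ref{depth} give
\begin{equation}\label{van}
H^i(Z_l)=0\quad\text{for }i<r\text{ and all }l,\qquad H^r(Z_1)=0 .
\end{equation}
As $Z_l$ lies in degrees at most $l+1$, it is acyclic if $l\leq r-2$, and also if $l=1$ and $r\geq2$. The case $l=0$ is Theorem \ref{Broer}. If $l=r=1$, the only remaining group is the cokernel of $R^1_V\to\Omega^1_V$, which vanishes by Lemma \ref{deRham}.

\smallskip
\emph{Step 2: $\chi(Z_l)=0$ for all $l$.} Denote the series \eqref{euler} by $\varepsilon(q,t)$, and set
\[
f(q,t)=\sum_lq^l\chi(Z_l)=\varepsilon(q,t)-M_V(q,t),\qquad e(q,t)=(1-qt^b)f(q,t).
\]
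Each $\chi(Z_l)$ is a polynomial by Proposition \ref{local}. By Proposition \ref{period},
\[
e(q,t)=\sum_{l=0}^{r+1}e_l(t)q^l,\qquad e_l\in\Z[t^{\pm1}].
\]

When $t=q^k$ with $k\geq1$, the infinite products in \eqref{euler} telescope:
\begin{equation}\label{telescope}
\varepsilon(q,q^k)=\frac{\bigl[\,\prod_{n=1}^{k-1}\det(1-q^n\Ad):V\,\bigr]}{\prod_{i=1}^r\prod_{n=2}^k(1-q^{km_i+n})},
\end{equation}
where the bracket is the multiplicity of $V$. Put $N=\sum m_i$, so that $\dim\g=2N+r$. Replacing $q$ by $q^{-1}$ multiplies the numerator and the denominator respectively by
\[
(-1)^{r(k-1)}q^{-(2N+r)k(k-1)/2}\qquad\text{and}\qquad(-1)^{r(k-1)}q^{-Nk(k-1)-r(k(k+1)/2-1)} .
\]
So it multiplies $\varepsilon(q,q^k)$ by $q^{r(k-1)}$. By \eqref{Msym} the same holds for $M_V(q,q^k)$. It follows that
\[
e(q^{-1},t^{-1})=-q^{-r-1}t^{r-b}e(q,t)
\]
on all the curves $t=q^k$, and hence identically. Thus $e_l=0$ if and only if $e_{r+1-l}=0$.

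By Step 1, $e_l\neq0$ forces both $l$ and $r+1-l$ to be at least $\max(2,r-1)$. This leaves only the case $r=3$, $l=2$, so $e(q,t)=e_2(t)q^2$ in every rank. Finally, \eqref{telescope} with $k=1$ and Theorem \ref{Broer} give $f(t,t)=\dim V^G-\dim(V^0)^W=0$. Therefore $e_2=0$, and $f=0$.

\smallskip
\emph{Step 3: the remaining levels.} By Step 2 and \eqref{van}, $Z_l$ is acyclic as soon as $\tp Z_l\leq r$. This is automatic for $l=r-1$. It then holds for $l=r$, because $H^{r+1}(Z_r)$ is the cokernel of $R_V^r\to\Omega_V^r$, which vanishes by Lemma \ref{deRham}.

By Proposition \ref{period} we have $\tp Z_{r+2}=\tp Z_{r+1}\leq r+1$, so $R_V^{r+2}=0$. Lemma \ref{deRham} then gives $R_V^{r+1}=\partial R_V^r$. We already know that $\res$ is bijective on $R_V^{r-1}$ and $R_V^r$, so $R_V^r=\partial R_V^{r-1}$. Hence $H^{r+1}(Z_{r+1})=R_V^{r+1}=0$, and $Z_{r+1}$ is acyclic. By Proposition \ref{period}, so is every $Z_l$ with $l>r$.
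\end{proof}

\section{Reeder's Conjecture and its Extensions}
\subsection{Current algebras}
Let $V$ be small. By Theorem \ref{main}, restriction maps $(\Omega(\g)\otimes V)^G$ onto the free $A$-module $\Omega_V$. Choose an $A$-linear section $\sigma$ that preserves the gradings. Its image consists of cocycles of $K(V)$, so we obtain a morphism of complexes
\begin{equation}\label{mult}
\cB\otimes\Omega_V\longrightarrow K(V),\qquad c\otimes\varphi\longmapsto c\,\sigma(\varphi).
\end{equation}

\begin{theorem}\label{super}
If $V=V_\lambda$ is small, then \eqref{mult} induces an isomorphism $\cB\otimes\Omega_V\cong H^\bullet(K(V))$. In particular
\begin{equation}\label{qt}
C_\lambda(q,t)=\prod_{i=1}^r\prod_{n\geq1}\frac{1-q^{n+1}t^{m_i}}{1-q^nt^{m_i+1}}\cdot\frac1{|W|}\sum_{w\in W}\mathrm{tr}(w,V_\lambda^0)\,\frac{\det_\h(1-qw)}{\det_\h(1-tw)} .
\end{equation}
\end{theorem}
\begin{proof}
Compose the induced map $\overline{\cB}\otimes\Omega_V\to\bK(V)$ with $\res$. The result is the augmentation of $\overline{\cB}$ tensored with the identity, which is a quasi-isomorphism. Now apply Theorem \ref{main} and Lemma \ref{bar}. Taking Euler characteristics gives \eqref{qt}.
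\end{proof}

To pass to truncated algebras we use Feigin's resolution, as in \cite[Section 2]{FGT}.

\begin{proof}[Proof of Theorem \ref{A}]
Let $\kappa$ be the odd derivation of $K$ with $\kappa\psi(z)=z^kx(z)$ and $\kappa x(z)=0$, and put $d_k=d+\kappa$. From \eqref{d} we get $d_k^2=0$. Give an element of degree $i$, level $l$ and $x$-degree $j$ the total degree $i+2j$ and the $z$-weight $l+kj$. Then $d_k$ raises the total degree by one and preserves the $z$-weight.

The elements $d_k\psi_{n+k}$ and $x_n$ differ by a polynomial in the $\psi$'s. So $K$ is freely generated by the coordinates of $\psi_1,\dots,\psi_{k-1}$ and of the pairs $\psi_n$, $d_k\psi_n$ with $n\geq k$. Killing these pairs gives a $G$-equivariant quasi-isomorphism
\[
\pi_k:(K,d_k)\longrightarrow C^\bullet(z\g[z]/z^k).
\]
Therefore $(K(V),d_k)$ computes $H^\bullet(\g[z]/z^k,\g;V)$.

Since $k\geq2$, the derivation $\kappa$ vanishes on $\Omega(\g)$. It also vanishes on the $p_{i,n}$, and \eqref{peta} gives
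\begin{equation}\label{kappa}
\kappa\eta_{i,n}=0\quad(n<k),\qquad\kappa\eta_{i,n+k}=\bigl(k(m_i+1)+n\bigr)p_{i,n}\quad(n\geq0).
\end{equation}
Equip $\cB\otimes\Omega_V$ with the differential defined by \eqref{kappa}, where $p_{i,0}$ acts on $\Omega_V$. Because $\sigma$ is $A$-linear, \eqref{mult} is a morphism from this complex to $(K(V),d_k)$. Filter both sides by the $x$-degree, which is bounded in each $z$-weight. Theorem \ref{super} then shows that this morphism is a quasi-isomorphism.

The source is the Koszul complex of the $p_{i,n}$, $n\geq0$, acting on a free module over the polynomial ring that they generate. Its cohomology is $\Lambda[\eta_{i,n}\mid2\leq n<k]\otimes\Omega_V/\m\Omega_V$, and we conclude by \eqref{modm}.
\end{proof}

For $k=2$ the Lie algebra $z\g[z]/z^2$ is abelian, so its cochain complex is $\Lambda\g$ with zero differential. As $V^*$ is small whenever $V$ is, Conjecture \ref{RC} follows.

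\subsection{A bigraded form of the conjecture}
The restriction of $\pi_2$ to $\Omega(\g)$ is the algebra homomorphism
\[
s:\Omega(\g)\longrightarrow\Lambda\g,\qquad\psi_1\longmapsto\psi_1,\quad x_0\longmapsto\tfrac12[\psi_1,\psi_1].
\]
It kills the $p_i$ and the coordinates of $[\psi_1,x_0]$, because they are coboundaries for $d_2$. Let $I\subset\Lambda\g$ be the ideal generated by $\bd\g$, that is, by the coordinates of $[\psi_1,\psi_1]$. Put $\gr\Lambda\g=\bigoplus_jI^j/I^{j+1}$.

\begin{corollary}\label{bigraded}
For small $V$ there is a canonical isomorphism
\[
(\Lambda\h\otimes\cH\otimes V^0)^W\cong(\gr\Lambda\g\otimes V)^G,
\]
under which $\Lambda^l\h\otimes\cH^j$ corresponds to the part of degree $l+2j$ of $I^j/I^{j+1}$. For trivial $V$ it is an isomorphism of algebras, and in general it is an isomorphism of modules over this algebra.
\end{corollary}
\begin{proof}
For $\varphi\in\Omega(\g)$ of $x$-degree $j$, let $\bar s(\varphi)$ be the class of $s(\varphi)$ in $I^j/I^{j+1}$. This defines a surjective algebra homomorphism $\bar s:\Omega(\g)\to\gr\Lambda\g$ that kills $J$ and $\m$. With Theorem \ref{main} we get a surjection
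\[
\Omega_V/\m\Omega_V\cong R_V/\m R_V\longrightarrow(\gr\Lambda\g\otimes V)^G .
\]
The two sides have the same dimension by Theorem \ref{A}. The last assertion holds because $\res$ and $\bar s$ are multiplicative.
\end{proof}

\subsection{The conjecture of De Concini and Papi}
The Killing form embeds $\Omega(\h)$ in $\Omega(\g)$, and $\Psi$ is the transpose of the restriction of $s$ to $\Lambda\h\otimes\cH$. A different normalization of the forms only multiplies each bihomogeneous component of $\Psi$ by a nonzero scalar.

\begin{proof}[Proof of Theorem \ref{B}(1)]
Choose a compact real form of $\g$ that contains a real form of $\h$. The negative of its Killing form induces positive definite Hermitian products on $\Lambda\g$, $\Omega(\g)$ and $\Omega(\h)$. All our maps are real, so transposes agree with adjoints. The adjoint of $\Omega(\h)\subset\Omega(\g)$ is $\res$, and $\Lambda\h\otimes\cH$ is the orthogonal complement of $\m\Omega(\h)$. Replacing $V$ by $V^*$, we thus have to study
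\[
(\Lambda\g\otimes V)^G\longrightarrow\Omega_V/\m\Omega_V,\qquad f\longmapsto\res(s^*f)\bmod\m .
\]
By Theorem \ref{A} it is enough to prove that this map is injective. Fix a Hermitian product on $V$.

Let $f\neq0$, and write $s^*f=\sum_jF_j$ with $F_j\in(\Omega(\g)\otimes V)^G$ of $x$-degree $j$. We have $F_0=f$, so there is a largest $j$ with $F_j\neq0$. Then $f$ is orthogonal to $I^{j+1}\otimes V$, since $I^{j+1}$ is the image under $s$ of the forms of $x$-degree $j+1$.

As $\bar s$ kills $J+\m\Omega(\g)$, the map $s$ sends the part of $x$-degree $j$ of this ideal into $I^{j+1}$. Hence $F_j$ is orthogonal to $(J+\m\Omega(\g))\otimes V$. Being nonzero, it does not belong to this subspace, so its class in $R_V/\m R_V$ is nonzero. By Theorem \ref{main}, $\res F_j\notin\m\Omega_V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}(2)]
Let $M\subset\Lambda\g$ be the $G$-submodule generated by $s(\Lambda\h\otimes\cH)$. A homomorphism $f:V\to\Lambda\g$ satisfies $\Psi^V(f)=0$ if and only if $f(V)$ is orthogonal to $M$. So all the $\Psi^V$ are injective if and only if $M=\Lambda\g$.

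Suppose that $\g$ is not of type $A_1$ or $A_2$. We claim that it has an abelian subalgebra $\mf a$ of dimension $r+1$. In $\mf{sl}_4$ and $\mf{sp}_4$ take the upper right $2\times2$ block. In type $G_2$ take the root spaces of the three highest roots. Any other $\g$ has a Levi subalgebra of type $A_3$ or $C_2$, and we add its center to the subalgebra just described.

The elements of $I$, viewed as alternating forms on $\g$, vanish on $\mf a$. So $\Lambda^{r+1}\mf a$ is orthogonal to $I$, an observation that goes back to Kostant \cite{Ko2}. Since $\Lambda^{r+1}\h=0$, the part of degree $r+1$ of $M$ lies in $I$. Therefore $M\neq\Lambda\g$.

In type $A_1$ all constituents of $\Lambda\g$ are small, and part (1) applies. Let $\g=\mf{sl}_3$. The only constituent that is not small is $V_{2\theta}$, and its highest weight vectors form the space $\Lambda^3\n\wedge\Lambda\h$. We have to show that this space lies in $M$.

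Let $a\in\h$ be a diagonal matrix whose entries are the three cube roots of unity. Its matrix square $a^2$ lies in $\h$. Since $(a,a)=0$, its square in $S(\h)$ is harmonic. Hence $M$ contains
\[
y\wedge\bd y,\qquad(\bd y)^2,\qquad y\wedge y^2\wedge\bd y,\qquad y^2\wedge(\bd y)^2
\]
for $y=a$, and so for every $y$ in the closure of the cone over the orbit of $a$. Put $e_1=E_{12}$, $e_2=E_{23}$, $e_3=E_{13}$, and let $h_1,h_2$ be the simple coroots. The closure contains $e=e_1+e_2$, because $e+c^3E_{31}$ is conjugate to $ca$ for $c\neq0$. It therefore contains $e_3$ as well. Up to a common nonzero factor,
\[
\bd e_3=(h_1+h_2)\wedge e_3\pm e_1\wedge e_2,\qquad\bd e\equiv h_1\wedge e_1+h_2\wedge e_2\pmod{e_3\wedge\g}.
\]
Take $y=e_3$ in the first two elements, and $y=e$, $y^2=e_3$ in the last two. Up to nonzero scalars we obtain the products of $e_1\wedge e_2\wedge e_3$ with $1$, $h_1+h_2$, $h_1-h_2$ and $h_1\wedge h_2$. These span $\Lambda^3\n\wedge\Lambda\h$.
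\end{proof}

\begin{rmk}
Injectivity of $\Psi^V$ would have implied that, for every $V$, the left hand side in Conjecture \ref{RC} is at most the right hand side. Theorem \ref{B} does not decide this inequality when $V$ is not small.
\end{rmk}

\section{Proof of Proposition \ref{local}}
The cohomology of $Z_l(V)$ is a finitely generated $A$-module, so it is enough to show that it is supported at the origin of $\Spec A=\h/W$. Fix $a\in\h$ with $a\neq0$. Its centralizer $L$ is a connected Levi subgroup of semisimple rank less than $r$. Let $\lv$, $\Phi_L$ and $W_L$ be its Lie algebra, root system and Weyl group, and put
\[
A_L=\C[\lv]^L=\C[\h]^{W_L},\qquad f=\prod_{\alpha\in\Phi\setminus\Phi_L}\alpha\in A_L,\qquad A'=A_L[f^{-1}].
\]
For $y\in\lv$, the number $f(y)$ is the determinant of $\ad y$ on $\lv^\perp$, and $f(a)\neq0$.

Choose generators $p^L_1,\dots,p^L_r$ of $A_L$ consisting of linear coordinates on the center of $\lv$ and of basic invariants of its simple factors. Write $p_i|_\lv=F_i(p^L_1,\dots,p_r^L)$ and $F_{ij}=\partial F_i/\partial p_j^L\in A_L$. The square of $\det(F_{ij})$ is a nonzero multiple of $f$, so $A'$ is \'etale over $A$. It is therefore enough to prove that $Z_l(V)\otimes_AA'$ is acyclic.

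Let $\bK^\lv$ be the algebra defined for $\lv$ and the $p_j^L$ as in Section 2.

\begin{lemma}\label{levi}
Restriction $(\bK^\lv\otimes V)^L\to(\Omega(\h)\otimes V^0)^{W_L}$ is a quasi-isomorphism.
\end{lemma}
\begin{proof}
Neither side changes if we replace $V$ by its invariants under the center of $L$. Each irreducible $L$-submodule of these invariants is a tensor product of representations of the simple factors of $\lv$, with weights in their root lattices. Every tensor factor has the weight zero, so its weights are weights of $V$. Hence it is small.

The map is now a direct sum of tensor products of restriction maps, for the simple factors and for one dimensional central factors. The former are quasi-isomorphisms by hypothesis. For a central factor the differential is $d\zeta_n=x_n$ $(n\geq1)$, $du_n=n\psi_n$ $(n\geq2)$, so the cohomology is $\C[x_0]\otimes\Lambda[\psi_1]$, as required.
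\end{proof}

Let $\lv_f$ and $\h_f$ be the open sets where $f\neq0$. The natural maps
\[
G\times^L\lv_f\longrightarrow\g\times_{\Spec A}\Spec A',\qquad W\times^{W_L}\h_f\longrightarrow\h\times_{\Spec A}\Spec A'
\]
are isomorphisms. Indeed, source and target are both \'etale over $\g$, respectively $\h$. The maps are bijective by the Jordan decomposition, because the stabilizers of a point of $\h_f$ in $G$ and $W$ are contained in $L$ and $W_L$. Taking invariants, we obtain
\[
\bK(V)\otimes_AA'=(K'\otimes V)^L,\qquad\Omega_V\otimes_AA'=(\Omega(\h)\otimes V^0)^{W_L}[f^{-1}],
\]
where $K'=\bK\otimes_{\C[\g]}\C[\lv_f]$. In view of Lemma \ref{levi}, the following lemma completes the proof of Proposition \ref{local}.

\begin{lemma}
There is an $L$-equivariant quasi-isomorphism $\phi:K'\to\bK^\lv[f^{-1}]$ that preserves the level and is compatible with restriction to $\h$.
\end{lemma}
\begin{proof}
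We construct $\phi$ as a homomorphism of $\C[\lv_f]$-algebras. On the coordinates of $x_n$ and $\psi_n$ it is restriction to $\lv$. The chain rule gives, for $n\geq1$,
\begin{align*}
p_{i,n}|_\lv&=\sum_jF_{ij}\,p^L_{j,n}+\sum_j\sum_{0<k<n}p^L_{j,k}\,c^{i,n}_{j,k},\\
\eta_{i,n}|_\lv&=\sum_jF_{ij}\,\eta^L_{j,n}+\sum_j\sum_{0<k<n}p^L_{j,k}\,\tilde c^{\,i,n}_{j,k},
\end{align*}
where $c^{i,n}_{j,k}$ and $\tilde c^{\,i,n}_{j,k}$ are polynomials in the cocycles $p^L$ and $\eta^L$, of level $n-k>0$. So $\phi$ commutes with $d$ if we set
\begin{align*}
\phi(\zeta_{i,n})&=\sum_jF_{ij}\,\zeta^L_{j,n}+\sum_j\sum_{0<k<n}\zeta^L_{j,k}\,c^{i,n}_{j,k},\\
\phi(u_{i,n})&=\sum_jF_{ij}\,u^L_{j,n}+\sum_j\sum_{0<k<n}\zeta^L_{j,k}\,\tilde c^{\,i,n}_{j,k}.
\end{align*}
This map is $L$-equivariant and compatible with restriction to $\h$.

Filter both algebras by the powers of the ideal of elements of positive level. The filtration is finite in each level. Each associated graded algebra is the graded symmetric algebra, over $\C[\lv_f]$, on the complex spanned by the generators of positive level with the linear part of $d$.

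Since $(F_{ij})$ is invertible, $\phi$ is surjective on these complexes of generators, and its kernel is spanned by the $\lv^\perp$-coordinates of $x_n$ and $\psi_n$, $n\geq1$. On the kernel the differential is $x_n\mapsto[x_0,\psi_n]$. As $\ad x_0$ is invertible on $\lv^\perp$, the kernel is acyclic. A quasi-isomorphism between bounded complexes of free modules induces one on tensor powers, and hence, in characteristic zero, on symmetric powers. So $\phi$ is a quasi-isomorphism.
\end{proof}

\section{Proof of Proposition \ref{period}}
We pass to a complex on which the affine Weyl group can be used. Up to a scalar factor its Euler characteristic is the kernel of Cherednik \cite{Ch}, and Lemmas \ref{reflection} and \ref{rotation} lift the known symmetries of that kernel to cohomology.

Let $\widehat Q=Q\oplus\Z\delta$. We give $z^n\g_\beta$ the root $\beta+n\delta$, with $\g_0=\h$. The affine simple roots are the simple roots $\alpha_1,\dots,\alpha_r$ and $\alpha_0=\delta-\theta$, with
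\[
\langle\mu+l\delta,\alpha_0^\vee\rangle=-\langle\mu,\theta^\vee\rangle,\qquad\langle\mu+l\delta,\alpha_j^\vee\rangle=\langle\mu,\alpha_j^\vee\rangle\quad(j\geq1).
\]
Put $\mf i=\n\oplus z\g[[z]]$. Let $E$ be the algebra defined like $\bK$, by \eqref{d}, \eqref{peta} and \eqref{zu}, except that $x(z)$ and $\psi(z)$ now both range over $\mf i$. Thus $x_0\in\n$, and there is a new term $\psi_0\in\n$. The $\eta_{i,n}$ do not involve $\psi_0$, so
\[
E=C^\bullet(\n;\bK\otimes_{\C[\g]}\C[\n]).
\]

We grade $E$ by $\widehat Q$. The coordinates of $x$ and $\psi$ along $z^n\g_\beta$ have degree $\beta+n\delta$, and $\zeta_{i,n}$, $u_{i,n}$ have degree $n\delta$. Each component $E(\hat\mu)$ is a finite dimensional complex, graded by the $x$-degree. We abbreviate $H(\hat\mu)=H^\bullet(E(\hat\mu))$. A factor $t^c$ in front of a graded space means that its $x$-degrees are raised by $c$. All isomorphisms between the spaces $H(\hat\mu)$ below preserve the cohomological degree.

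\begin{lemma}\label{filtration}
The complex $\bK_l(V)/\m\bK_l(V)$ is quasi-isomorphic to a complex with a finite filtration whose quotients are the $E(\mu+l\delta)$, where $\mu$ runs over the weights of $V$ with multiplicity.
\end{lemma}
\begin{proof}
Theorem \ref{Hes}, applied to each term of $\bK_l\otimes V$, gives a quasi-isomorphism to $C^\bullet(\n;\bK_l\otimes_{\C[\g]}\C[\n]\otimes V)^T$. Filter $V$ by $(\h\oplus\n)$-submodules with one dimensional quotients, and note that $T$ acts on $E(\mu+l\delta)$ with weight $-\mu$.
\end{proof}

For $y\in\h$, define $\eta^y_{i,n}\in E$ as in \eqref{peta}, with $z\partial_z$ replaced by the derivation $z\partial_z+\ad y$. The map $\nabla p_i$ is equivariant, so $d(\nabla p_i(x),y)=-(\nabla p_i(x),[y,\psi])$. Let $u^y_{i,n}$ be $u_{i,n}$ minus the coefficient of $z^n$ in $(\nabla p_i(x),y)$. Then
\begin{equation}\label{uy}
du^y_{i,n}=\eta^y_{i,n}.
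\end{equation}
The $u^y_{i,n}$ have the same gradings as the $u_{i,n}$ and can replace them as free generators of $E$.

The next lemma adapts a rank one argument of the kind used by Demazure \cite{De} and Broer \cite{Br93} on the flag variety and its cotangent bundle.

\begin{lemma}\label{reflection}
Let $\alpha$ be an affine simple root, and let $\hat\mu\in\widehat Q$ satisfy $m=\langle\hat\mu,\alpha^\vee\rangle\geq1$. If $H(\hat\mu-k\alpha)=0$ for $0<k<m$, then $H(\hat\mu)\cong t\,H(\hat\mu-m\alpha)$.
\end{lemma}
\begin{proof}
Let $\mf s\cong\mf{sl}_2$ be generated by the root spaces of $\pm\alpha$, and let $e\in\mf s$ be a root vector for $\alpha$. Write $\mf i=\C e\oplus\mf u$, where $\mf u$ is the product of the other root spaces. Then $\mf u$ contains $[\mf i,\mf i]$ and is stable under $\mf s$. So the coordinates $\xi$ of $x$ and $\vartheta$ of $\psi$ along $e$ are cocycles. Setting $F=E/\xi E$, we get exact sequences of complexes
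\begin{equation}\label{ses}
0\longrightarrow t\,E(\hat\nu-\alpha)\xrightarrow{\ \xi\ }E(\hat\nu)\longrightarrow F(\hat\nu)\longrightarrow0 .
\end{equation}

Take $y=\theta^\vee/2$ if $\alpha=\alpha_0$, and $y=0$ otherwise. Then $z\partial_z+\ad y$ annihilates $\mf s$. Let $D$ be the free algebra on the $\mf u$-coordinates of $x$ and $\psi$ and on the $\zeta_{i,n}$ and $u^y_{i,n}$, so that $F=D\oplus\vartheta D$. Let $\mf s$ act on $D$ through its action on $\mf u$, and trivially on $\zeta$ and $u^y$. This action is locally finite. By the choice of $y$, the images of $p_{i,n}$ and $\eta^y_{i,n}$ in $F$ do not involve $\vartheta$ and are $\mf s$-invariant. Hence $D=F/\vartheta F$ is a complex of $\mf s$-modules, and $F=C^\bullet(\C e;D)$. In other words, $F(\hat\nu)$ is the total complex of
\[
e:D(\hat\nu)\longrightarrow D(\hat\nu-\alpha).
\]
The coroot $\alpha^\vee$ acts on $D(\hat\nu)$ by $-\langle\hat\nu,\alpha^\vee\rangle$. So this map is injective if $\langle\hat\nu,\alpha^\vee\rangle\geq1$ and surjective if $\langle\hat\nu,\alpha^\vee\rangle\leq1$.

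If $m=1$, then $F(\hat\mu)$ is acyclic, and \eqref{ses} gives the claim. Let $m\geq2$ and put $\hat\mu'=\hat\mu-(m-1)\alpha$. For $\hat\nu=\hat\mu$, the cokernel of $e$ is isomorphic to the complex of lowest weight vectors in $D(\hat\mu-\alpha)$, which have weight $2-m$. For $\hat\nu=\hat\mu'$, the kernel of $e$ is the complex of highest weight vectors in $D(\hat\mu')$, which have weight $m-2$. The operator $e^{m-2}$ identifies these two complexes, so $H^i(F(\hat\mu))\cong H^{i-1}(F(\hat\mu'))$. As $E(\hat\mu-\alpha)$ and $E(\hat\mu')$ are acyclic, \eqref{ses} gives
\[
H^i(E(\hat\mu))\cong H^i(F(\hat\mu))\cong H^{i-1}(F(\hat\mu'))\cong t\,H^i(E(\hat\mu-m\alpha)).\qedhere
\]
\end{proof}

\begin{lemma}\label{rotation}
Let $\omega$ be a dominant minuscule coweight. There is $w\in W$ such that $H(\mu+l\delta)\cong H(w\mu+(l+\langle\mu,\omega\rangle)\delta)$ for all $\mu\in Q$ and $l\in\Z$.
\end{lemma}
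\begin{proof}
The automorphism $\Ad(z^\omega)$ of $\g((z))$ sends $\mf i$ to $\n'\oplus z\g[[z]]$. The roots of $\n'$ are the $\beta$ with $\langle\beta,\omega\rangle=-1$ and the positive $\beta$ with $\langle\beta,\omega\rangle=0$. They form a positive system, so some $w\in W$ takes them to $\Phi^+$. If $\dot w\in G$ represents $w$, then $\gamma=\Ad(\dot wz^\omega)$ preserves $\mf i$ and sends the root $\beta+n\delta$ to $w\beta+(n+\langle\beta,\omega\rangle)\delta$.

The substitution $x\mapsto\gamma x$, $\psi\mapsto\gamma\psi$ fixes $p_{i,n}$. It sends $\eta_{i,n}$ to $\eta^\omega_{i,n}$, because $\gamma^{-1}\circ z\partial_z\circ\gamma=z\partial_z+\ad\omega$. By \eqref{uy} it extends to an automorphism of the differential algebra $E$, with $\zeta_{i,n}\mapsto\zeta_{i,n}$ and $u_{i,n}\mapsto u^\omega_{i,n}$. This automorphism identifies the components as claimed.
\end{proof}

\begin{proof}[Proof of Proposition \ref{period}]
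\emph{Step 1: a fixed level.} We claim that for every dominant $\nu\leq\lambda$ there are integers $c(\mu)$, $\mu\in W\nu$, such that for all $l>r$
\begin{gather}
H(\mu+l\delta)\cong t^{c(\mu)}H(\nu+l\delta)\qquad(\mu\in W\nu),\label{orbit}\\
\tp\bK_l(V_\nu)=\tp E(\nu+l\delta),\qquad\chi(\bK_l(V_\nu))=\frac{\sum_{\mu\in W\nu}t^{c(\mu)}}{\prod_i(1-t^{m_i+1})}\,\chi(E(\nu+l\delta)).\label{compare}
\end{gather}
We argue by induction on $\nu$. The claim for the smaller weights, together with the hypothesis of the proposition, shows that
\begin{equation}\label{inner}
H(\mu+l\delta)=0\quad\text{if $l>r$ and $\mu$ is a weight of $V_\nu$ outside $W\nu$.}
\end{equation}
This applies to the interior points of the root string that joins an element of $W\nu$ to one of its reflections. So Lemma \ref{reflection} for $\alpha_1,\dots,\alpha_r$ gives \eqref{orbit}, with shifts that do not depend on $l$.

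In the filtration of Lemma \ref{filtration} for $V_\nu$, the quotients indexed by $W\nu$ all have the same top degree, and the others are acyclic. By the long exact sequences, the filtered complex has that same top degree. For a bounded complex of graded free $A$-modules of finite rank, reduction modulo $\m$ preserves the top degree, by Nakayama's lemma, and multiplies $\chi$ by $\prod_i(1-t^{m_i+1})$. This proves \eqref{compare}.

\smallskip
\emph{Step 2: changing the level.} Let $S$ be the set of nonzero integers $|\langle\mu,\omega\rangle|$, where $\mu\in W\lambda$ and $\omega$ is either $\theta^\vee$ or a dominant minuscule coweight. For each $m\in S$ there is an integer $b_m$ such that
\begin{equation}\label{jump}
H(\lambda+(l+m)\delta)\cong t^{b_m}H(\lambda+l\delta)\qquad\text{for all }l>r.
\end{equation}
For minuscule $\omega$ this follows from Lemma \ref{rotation} and \eqref{orbit}. For $\omega=\theta^\vee$, choose $\mu\in W\lambda$ with $\langle\mu,\theta^\vee\rangle=-m$, and put $\hat\mu=\mu+(l+m)\delta$. Then
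\[
\hat\mu-k\alpha_0=\mu+k\theta+(l+m-k)\delta .
\]
For $0<k<m$ these components are acyclic by \eqref{inner}. So Lemma \ref{reflection} for $\alpha_0$ and \eqref{orbit} give \eqref{jump}.

\smallskip
\emph{Step 3: the elements of $S$ have no common factor.} The orbit $W\theta^\vee$ generates the coroot lattice, and together with the minuscule coweights it generates the coweight lattice. If some $k\geq2$ divided every element of $S$, then $\lambda/k$ would be a nonzero dominant element of $Q$. This would give $\lambda\geq k\theta_s\geq2\theta_s$, so $2\theta_s$ would be a weight of $V_\lambda$, which is impossible for small $V_\lambda$.

Hence there are two sums of elements of $S$, repetitions allowed, that differ by one. Applying \eqref{jump} repeatedly, we reach a common level starting from $l$ and from $l+1$. We obtain an integer $b$, independent of $l$, such that
\[
H(\lambda+(l+1)\delta)\cong t^bH(\lambda+l\delta)\qquad\text{for all }l>r.
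\]
The proposition now follows from \eqref{compare}.
\end{proof}

\end{document}
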